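# Complete embedded minimal surfaces in $\mathbb R^3$ with prescribed topology and Jordan boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open connected surface, orientable or not, whose ends all have infinite genus is homeomorphic to a complete bounded embedded minimal surface in $\mathbb R^3$. This is the existence half of the embedded Calabi–Yau conjecture of Martín, Meeks, Nadirashvili, Pérez and Ros. Such surfaces approximate every compact connected embedded minimal surface, and their limit sets can have dimension one. In particular, the Jordan curves that bound complete embedded minimal surfaces are dense among all Jordan curves.

## 1. Introduction

In the 1960s Calabi asked whether a complete minimal surface in $\mathbb R^3$ has to be unbounded. Nadirashvili [N] answered by immersing a complete minimal disk in a ball, and Yau [Y] then asked whether such examples can be embedded. For immersions there is no topological obstruction, by work of Alarcón, Ferrer and Martín [AFM] and of Ferrer, Martín and Meeks [FMM].

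For embeddings there are obstructions. A complete embedded minimal surface with compact boundary, finite genus and countably many ends is proper. This is due to Colding and Minicozzi [CM] for finite topology (see also [MR]), and to Meeks, Pérez and Ros [MPR] in general. Martín, Meeks, Nadirashvili, Pérez and Ros proposed the following answer to Yau's question (see [FMM, MP]).

**Embedded Calabi–Yau conjecture.** *An open connected surface admits a complete bounded minimal embedding in $\mathbb R^3$ if and only if each of its ends has infinite genus.*

Kapouleas [K] discusses the natural approach to existence, which is to desingularize immersed examples, and identifies triple points as the obstacle. Aryan and McWeeney [AM] recently constructed complete nonproper embedded minimal hypersurfaces of dimension at least three. Their examples are unbounded.

A second line of work links complete surfaces to the Plateau problem. Martín and Nadirashvili [MN] found Jordan curves spanned by complete immersed minimal disks. Alarcón obtained complete immersions of any finite orientable topology that extend continuously to the boundary [A1], and made them proper in strictly convex domains [A2]. Alarcón, Drinovec Drnovšek, Forstnerič and López [ADFL] obtained Jordan boundaries with any bordered conformal type. By [CM], all these surfaces have self-intersections. For embedded surfaces we use the following notion.

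**Definition 1.** The *limit set* $\mathcal L(M)$ of a surface $M\subset\mathbb R^3$ consists of the limits in $\mathbb R^3$ of divergent sequences of $M$. The limit set of an end is defined likewise. A bounded surface $M$ is *bounded by* a Jordan curve $\Gamma$ if $\mathcal L(M)=\Gamma$ and $M\cap\Gamma=\emptyset$.

Our aim is to prove the following result.

**Theorem.** *Every open connected surface, orientable or not, whose ends all have infinite genus admits a complete bounded minimal embedding in $\mathbb R^3$.*

*Moreover, every Jordan curve in $\mathbb R^3$ is a uniform limit of Jordan curves that bound complete embedded minimal surfaces.*

To our knowledge, no complete embedded nonorientable minimal surface in $\mathbb R^3$ was known, nor any complete embedded minimal surface bounded by a Jordan curve.

The main step is local. We enlarge the intrinsic diameter of an embedded minimal surface inside an arbitrarily thin tube about its boundary. To do so we place in the tube a very wide mean convex annulus, rolled up like a scroll, and grow the surface along it. Different ends grow in disjoint tubes, and this gives control of the topology. Each growth step first bends the surface freely. The mean curvature so created is then balanced by many catenoidal necks leading to new sheets. These sheets are ordered so that they can be desingularized one at a time, and no triple point is ever resolved.

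The hypothesis on the ends is sharp for surfaces with countably many ends (Corollary 1). We do not prove its necessity for uncountably many ends, and we do not treat the versions of the conjecture that prescribe a smooth domain.

## 2. Preliminaries and background

We write $H$ for the trace of the second fundamental form and $\delta^H$ for the Hausdorff distance. On a one-sided surface, functions defining graphs are sections of the normal bundle.

**Definition 2.** Let $U\subset\mathbb R^3$ be open. A compact surface $M$ is *approximated outside $U$* by a class of surfaces if there are surfaces $M^k$ in the class, and diffeomorphisms $\Phi_k$ of $\mathbb R^3$ tending smoothly to the identity, such that $M^k$ and $\Phi_k(M)$ coincide outside a compact subset of $U$.

This relation is transitive.

### 2.1. Graphs

Let $B$ be a compact connected immersed surface with nonempty boundary. For graphs along a transversal field, the Euler–Lagrange operator of the area is
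$$\mathcal H(u)=\operatorname{div}F_q(x,u,Du)-F_u(x,u,Du).$$
It is a positive multiple of $H$. It maps $C^{1,1/3}$ smoothly to $C^{-1,1/3}:=\{\operatorname{div}Y+h:\ Y,h\in C^{1/3}\}$.

**Lemma 1.** *Let $u_0\in C^{1,1}(B)$ be smooth near $\partial B$, and let $L=D\mathcal H(u_0)$.*

*(a) For small $f\in C^{-1,1/3}$, the equation $\mathcal H(u)=\mathcal H(u_0)+f$ has a solution $u=u_0+Gf+O(\|f\|^2)$ in $C^{1,1/3}$, depending smoothly on $f$. Here $G$ is a right inverse of $L$ that is also bounded from $W^{-1,3}$ to $W^{1,3}$. The boundary values of $u-u_0$ lie in a fixed finite-dimensional space of smooth functions.*

*(b) If $u_0$ is smooth, solutions of $L\varphi=0$ can be given any 1-jet at one point, or any values at two points. Each is tangent to a family of solutions of $\mathcal H(u)=\mathcal H(u_0)$.*

*Proof.* By unique continuation, the normal derivative is injective on the Dirichlet kernel of $L$. Admitting these normal derivatives as boundary values makes $L$ surjective. The implicit function theorem now gives (a) and the last claim of (b).

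For the first claim, extend $L$ to a larger surface. Suppose that a nontrivial combination of the given evaluations annihilates all solutions. By the Fredholm alternative and Green's formula it equals $L\psi$, where $\psi$ has zero Cauchy data on the boundary. Then $\psi$ is supported at the points, so $L\psi$ has order at least two, a contradiction. ∎

Suppose that $f$ has zero mean on each of some nonoverlapping squares or triangles of size $d$ and bounded shape, and vanishes elsewhere. Solving $\operatorname{div}Y=f$ in $W^{1,3}_0$ on each cell $Q$ gives
$$\|f\|_{C^{-1,1/3}}\le C\max_Q\|f\|_{L^3(Q)},\qquad \|f\|_{W^{-1,3}}\le Cd\,\|f\|_{L^3}.\tag{1}$$

The next lemma plays the role of the bridge principle in [FMM].

**Lemma 2.** *Let $B$ be embedded, and let $K\subset\operatorname{int}B$ be the union of a compact minimal subsurface and finitely many arcs. Then some arbitrarily $C^1$-small perturbation of $B$ is minimal on a neighborhood of $K$. The perturbation is $C^\infty$-small on compact subsets of $\operatorname{int}K$.*

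*Proof.* Apply Lemma 1(a) to $f=-\zeta\mathcal H(0)$, where $\zeta$ is a cutoff equal to $1$ near $K$. As its support shrinks to $K$, $f\to0$ in $L^3\subset C^{-1,1/3}$. ∎

### 2.2. Layered surfaces

**Definition 3.** A compact immersed surface is *layered* if it is divided by curves into compact pieces $M_0,\dots,M_k$ such that:

- each piece is embedded, and $M_1,\dots,M_k$ are orientable;
- no point of the *seam* $c_i=M_i\cap(M_0\cup\dots\cup M_{i-1})$ has the same image as another point of $M_0\cup\dots\cup M_i$.

This condition is $C^1$-open. It allows triple points.

We also use surfaces with *caps*. These are $C^1$ immersions that are smooth on each of finitely many disjoint closed interior disks, the caps, and on the closure of their complement. A smooth perturbation of the complement extends over the caps with comparable size.

By Lemma 1(b) and Sard's theorem, a small perturbation makes all self-intersections transversal without changing $\operatorname{supp}H$ outside the caps. We call this *general position*.

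## 3. Preliminary lemmas

### 3.1. Removing a double curve

A general theorem of the following kind was announced by Kapouleas, with an outline of proof [K]. We prove the version that we need. We use Whitham's averaged Lagrangian [W] and the decomposition into hemispheres of Montiel and Ros [MoR].

**Lemma 3.** *Let $M$ be a compact immersed minimal surface with no closed component. Let $\gamma_1,\gamma_2\subset M$ be disjoint interior circles, or disjoint arcs ending transversally on $\partial M$, mapped diffeomorphically onto one embedded curve $\gamma$. Assume that the two sheets are transversal and two-sided along $\gamma$.*

*After an arbitrarily thin collar of $\partial M$ is removed, $M$ is a Hausdorff limit of minimal surfaces in which the two sheets are replaced, in a tube about $\gamma$, by one embedded surface. The convergence is smooth and graphical away from $\gamma_1\cup\gamma_2$.*

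*Proof.* Choose coordinates $(x_1,x_2,s)$ in a tube so that the sheets are $\{x_2=0\}$ and $\{x_1=0\}$, and the metric along $\gamma$ is
$$g_s=dx_1^2+dx_2^2+2\cos2\theta(s)\,dx_1dx_2+ds^2 .$$
We work in the abstract manifold formed by this tube and a thickening of the rest of $M$, and we allow any metric. Near $\gamma$, graphs are taken in the coordinate directions.

We may assume that $\gamma$ is closed. Otherwise, close the tube to a solid torus, continuing both sheets and the metric. Adding $x_2a(x_1,s)\,dx_1^2$ to the metric changes the mean curvature of $\{x_2=0\}$ by a nonzero multiple of $a$. It only multiplies that of $\{x_1=0\}$ by a positive factor. This correction and the symmetric one make both sheets minimal in the added part, which we discard at the end.

Dirichlet eigenvalues increase strictly when a collar is removed. So we may also assume that no Jacobi field of $M$ vanishes on $\partial M$.

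**Step 1: a formal solution.** Scherk's surface
$$\mathcal S_s:\quad \cos^2\theta\,\cosh(X_1+X_2)-\sin^2\theta\,\cosh(X_1-X_2)=\cos z$$
is minimal for $g_s$, with $z$ in place of $s$. It is symmetric in the planes $z\in\pi\mathbb Z$. Its Gauss map $(\nu_1,\nu_2,\nu_z)$ takes the part $0\le z\le\pi$ conformally onto a closed hemisphere minus four boundary points.

Define $k_0(s)>0$ by $k_0^2=\int\nu_z^2$ over one period, and put
$$\mathcal T=\{(s,X,z):\ (k_0X,z)\in\mathcal S_s\},\qquad z\in\mathbb R/2\pi\mathbb Z.$$
On the $i$-th of the four wings, one coordinate has modulus $t\to\infty$ and the other converges exponentially to some $b_i(s)$. Let $\chi_i(t)$ be a cutoff equal to $1$ far out on that wing. Let $\mathcal D$ be the space of functions on $\mathcal T$ that decay, with all derivatives, faster than any power of $t$.

The unknowns are power series in a small parameter $\tau$:
$$k=k_0+\tau k_1+\cdots,\quad V=V_0+\tau V_1+\cdots,\quad w=w_0+\tau w_1+\cdots,\quad f=\tau f_1+\cdots .$$
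Here $k_j(s)\in\mathbb R$, $V_j(s)\in\mathbb R^2$ and $f_j\in\mathcal D$. The $w_j$ are smooth on $M$ cut along $\gamma_1\cup\gamma_2$ and vanish on $\partial M$. On the four new edges, $w_0=b_i$.

Displace $\mathcal T$ by $f+\sum\chi_i\,(w(\tau t,s)-b_i)$ along a transversal field in the $(X,z)$ directions, equal to the coordinate field on the wings. Intersect the result with $z=\varphi(s)+\vartheta$, where $\varphi'=k/\tau$. Map it to the tube by $x=\tau(X+V(s))$. Away from $\gamma$ this surface continues as the graph of $\tau w$, moved by a fixed cutoff of the translation $\tau V$.

We solve $H=\tau\lambda\eta$ to all orders, where $\lambda\in\mathbb R$ and $\eta$ is a smooth function vanishing near $\gamma_1\cup\gamma_2\cup\partial M$. The case of interest is $\lambda=0$, and the derivative in $\lambda$ will supply test functions.

Away from $\gamma$ the equations are
$$L_M(w_j+V_j^\perp)=\text{terms involving only }\lambda\eta\text{ and }w_l,V_l\ (l<j).\tag{2}$$
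Here $L_M$ is the linearized operator of $M$, and $V_j^\perp$ is the transversal component of the cut-off translation.

Near $\gamma$, expand $h=\tau H=\sum_{j\ge1}\tau^jh_j$ at fixed points of $\mathcal T$. Rescaled derivatives along $\gamma$ act as $\tau\partial_s+k\partial_z$, so $\varphi$ does not appear. Suppose that $f_l$, $k_l$ and the edge values of $w_l$ are known for $l<j$, and that $w_l,V_l$ are known for $l<j-1$. Then
$$h_j=L_0\Big(f_j+\sum_i\chi_i\big(w_j(0,s)+t\,\partial w_{j-1}(0,s)\big)\Big)+e_j+\text{known terms}.$$
Here $L_0$ is the linearized operator of Scherk's surface, and $\partial$ is the derivative into the wing. The known terms lie in $\mathcal D$, by (2). The term $e_j\in\mathcal D$ is the linear effect of $k_j$ and $V_{j-1}$, which change the period and the constant metric at $s$.

For $\psi\in\mathcal D$, the equation $L_0Y=\psi$ is solvable in $\mathcal D+\operatorname{span}\{\chi_i\}$ if $\psi$ is orthogonal to $\nu_1,\nu_2,\nu_z$ for each $s$. Indeed, the Gauss map turns it into an equation for $\Delta+2$ on $\mathbb S^2$ with data in $H^{-1}$, and solutions of finite energy approach constants on the ends. We now arrange these three conditions.

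*The conditions for $\nu_1,\nu_2$.* For any period and any constant metric, the mean curvature vector integrates to zero over a period, because opposite wings have opposite conormals. Hence $e_j$ contributes nothing. By Green's formula, the two conditions prescribe the jumps of the normal derivative of $w_{j-1}$ across $\gamma_1$ and $\gamma_2$. The jumps of its values are already known. Since $M$ is nondegenerate, (2) has a unique solution $w_{j-1}+V_{j-1}^\perp$ with these jumps. The known edge values then determine $V_{j-1}$ and $w_{j-1}$.

*The condition for $\nu_z$.* Let $\tau Z$ be the normal velocity of the surface as $\vartheta$ varies. Write $dA\,d\vartheta=\tau\,d\mu_s\,ds$, and put $J(s)=-\int Z\,ds(\nu)\,d\mu_s$. If $F=0$ defines the displaced $\mathcal T$, the area integrated in $\vartheta$ is
$$\tau\int\delta(F)\,\big|(\partial_XF,\ \tau\partial_sF+k\partial_zF)\big|_g\sqrt{\det g}\;dX\,dz\,ds .$$
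Vary $\varphi$ and compare with the first variation formula. This gives
$$\tau J'=\int hZ\,d\mu_s .$$
At $\tau=0$ we have $Z=-\nu_z/k_0$ and $J=1$. So the third condition holds if $J=1+O(\tau^j)$, which we include in the induction hypothesis.

We can therefore solve $h_j=0$ for $f_j$ and the edge values of $w_j$. Replacing $k_0$ by $(1+\epsilon)k_0$, in both $\mathcal T$ and $k$, dilates Scherk's surface. This gives a homogeneous solution, with $k_j=k_0$, along which $J$ has derivative $-2$. Adding a multiple of it, depending on $s$, achieves $J=1+O(\tau^{j+1})$. The induction is complete, and all choices can be made smooth in $\lambda$.

Truncate the series at a large order $N$, and cut off the decaying terms at $t\sim\tau^{-1/2}$. For each large integer $m$ choose $\tau$ with $\oint k=2\pi m\tau$. We obtain surfaces with boundary $\partial M$, embedded in the tube, with $H=\tau\lambda\eta+O(\tau^{N-C})$. This holds in $C^1$, also after differentiation in $\vartheta$ or $\lambda$. Constants $C$ in exponents are independent of $N$.

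Let $\Sigma_\vartheta$ be the surface with $\lambda=0$, and $L$ its Jacobi operator. Let $\tau y$ be the normal velocity in $\lambda$ at $\lambda=0$. Since $\partial_\lambda k=O(\tau)$ and $\partial_\lambda\tau=O(\tau^2)$, the function $y$ is uniformly bounded. Both $Z$ and $y$ vanish on the boundary, and
$$LZ=O(\tau^{N-C}),\qquad Ly=\eta+O(\tau^{N-C}).\tag{3}$$

**Step 2: a spectral gap.** We claim that, for some $c>0$ independent of $m$ and $\vartheta$, $L$ has at most one Dirichlet eigenvalue in $(-c,c)$. We first prove this on the part $\Sigma^\delta=\{\tau t\le\delta\}$, for a small fixed $\delta$. Let $Q$ be the index form.

The levels $\varphi+\vartheta\in\pi\mathbb Z$ divide $\Sigma^\delta$ into $2m$ cells. After rescaling, each is half a period of Scherk's surface, truncated at $t=T=\delta/\tau$. The error in the metric is $O(\tau(1+t))$. The error in the potential $|A|^2$ is $O(\tau(1+t)^{-4}+\tau^2)$.

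*Positive directions.* On one cell, let $u$ vanish for $t\ge T$ and have zero mean on the hemisphere. Write $u=\beta_1\nu_1+\beta_2\nu_2+v$, with $v$ orthogonal to $1,\nu_1,\nu_2$. Put $E=\int|\nabla v|^2+|A|^2v^2$ on the model.

The Neumann spectrum of the hemisphere begins $0,2,2,6$, so the model form is at least $E/2$. Integration along the wings gives
$$|\beta|^2\le CTE,\qquad \int(1+t)^{-4}v^2\le CE,\qquad \int_{t\le T}u^2\le CT^2E .$$
The errors therefore total at most $C\delta E$. Fixing $\delta$ small, we get $Q(u)\ge c\|u\|_{L^2}^2$ on a subspace of codimension $2m$, with the norm taken in the original scale.

*Negative directions.* Let $\psi_1,\dots,\psi_{2m}$ have zero sum, and put $D=\sum(\psi_{j+1}-\psi_j)^2$ with cyclic indices. Let $\psi(s)$ equal $\psi_j$ on the $j$-th cell, interpolated linearly in layers of rescaled width $\epsilon^2$ about the interfaces. In these layers $|Z|\le C(\epsilon^2+\tau)(1+t)^{-2}$. Since $\sum\psi_j^2\le C\tau^{-2}D$, (3) gives
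$$Q(\psi Z)=\int Z^2|\nabla\psi|^2-\int\psi^2ZLZ\le (C\epsilon^2+o(1))D .$$

The conormal derivative of $\nu_z$ does not vanish on the interfaces. Integration by parts therefore provides uniformly bounded bumps $\zeta_j$, with disjoint supports, one on each interface, such that
$$Q(\psi Z,\zeta_j)=-(1+O(\epsilon)+o(1))(\psi_{j+1}-\psi_j)+O(\tau^{N-C})|\psi_j| .$$
Fix $\epsilon$ small, and put $u=\psi Z+\epsilon\sum(\psi_{j+1}-\psi_j)\zeta_j$. Then $Q(u)\le-\epsilon D\le-c\|u\|^2_{L^2}$. These functions form a space of dimension $2m-1$. The min-max principle proves the claim on $\Sigma^\delta$.

*The whole surface.* Suppose that the claim fails on a sequence of surfaces $\Sigma_\vartheta$. Let $\zeta$ be a cutoff supported in $\Sigma^\delta$ and equal to $1$ on $\Sigma^{\delta/2}$. There are then functions $u$ with $\|u\|=1$ and $\|Lu\|\to0$, such that $\zeta u$ is orthogonal to the exceptional eigenfunction of $\Sigma^\delta$.

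By (3), $\int u\eta\to0$ for every $\eta$. Elliptic estimates give $u\to0$ in $H^1$ away from $\gamma$. Hence $c\|\zeta u\|\le\|L(\zeta u)\|\to0$, which contradicts $\|u\|=1$.

**Step 3: the exact solution.** By (3) and Step 2, the compression of $L$ to $Z^\perp$ has a uniformly bounded inverse in $L^2$. Schauder estimates at scale $\tau$ bound this inverse, and the quadratic part of $H$, by $\tau^{-C}$ in Hölder norms.

For large $N$, the contraction principle gives a normal graph over $\Sigma_\vartheta$ with the same boundary and with $H=\kappa(\vartheta)Z$ for a number $\kappa(\vartheta)$. The graph function and its $\vartheta$-derivative are $O(\tau^{N-C})$. The area of this graph is periodic in $\vartheta$, with derivative $-\kappa\tau(1+o(1))\int Z^2$. At a critical point $\kappa=0$, and the graph is the required surface. ∎

### 3.2. Removing the mean curvature

Fix open sets $O,U\subset\mathbb R^3$. Let $\mathcal J$ be an open set of pointed planes. A compact surface is *$\mathcal J$-admissible* if its boundary is nonempty and lies in $O$, and its tangent planes at the points of $\operatorname{supp}H$ outside $O$ belong to $\mathcal J$.

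Let $\mathcal J'$ consist of the planes $T_pS$, where $S\subset U$ is connected, orientable, embedded and $\mathcal J$-admissible, and $p\notin\operatorname{supp}H$ is an interior point. By Lemma 1(b), $S$ belongs to a smooth family $S_\xi$ of such surfaces, indexed by the pointed planes $\xi$ near $T_pS$, with $S_\xi$ tangent to $\xi$. In particular $\mathcal J'$ is open.

In the next lemma necks act as point forces, as in the doubling constructions of [K]. The analysis of a single neck is in the style of [MPP].

**Lemma 4.** *Let $M$ be connected, layered and $\mathcal J'$-admissible, with $\operatorname{supp}H$ and the pieces $M_i$, $i\ge1$, contained in $U$. Then $M$ is approximated outside $U$ by connected layered $\mathcal J$-admissible surfaces with the same containment properties.*

*Proof.* **Step 1: convex caps.** Take a triangulation containing the seams, and subdivide it regularly into triangles of size $d$. In each triangle that meets $\operatorname{supp}H$, choose two points at distance at least $cd$ from each other and from the sides. Place there radial bumps of radius $\varrho=d^{5/4}$. Choose their masses with absolute values comparable to $d^2$, and with sum equal to the integral of $\mathcal H(0)$ over the triangle.

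By (1) and Lemma 1, there is $u$ with $\mathcal H(u)$ equal to the sum of the bumps, and
$$\|u\|_{C^{1,1/3}}\le Cd^2\varrho^{-4/3}=Cd^{1/3}.$$
At the center $p$ of a bump of mass $m$, subtract from $u(p+\varrho y)$ its affine part and divide by $m$. The gradients of these functions have bounded $C^{1/3}$ seminorm on disks exhausting $\mathbb R^2$. By elliptic estimates and Liouville's theorem, they converge smoothly to the radial potential of the unit bump. For $|y|\ge1$ this is $\frac1{2\pi}\log|y|$ plus a constant.

On $|y|\le2$ we can therefore substitute a function smoothly close to $|y|^2/16\pi$ plus a constant, with the same 1-jet on $|y|=2$. This gives a cap whose principal curvatures have the same sign and size comparable to $d^{-1/2}$. We make this substitution for every such disk that is not contained in $O$. The surface remains layered.

Finitely many relatively compact families $S_\xi$ cover the tangent planes of $M$ on $\operatorname{supp}H\setminus O$. Their curvatures are bounded. So, for small $d$, each cap $D$ misses all boundaries and has a family with the following property:

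$(*)$ for $p\in D$ and $\xi=T_pD$, the surface $S_\xi$ meets $D$ only at $p$, and the difference of their second fundamental forms at $p$ is definite.

Property $(*)$ survives small perturbations. It thus suffices to remove one cap $D$ by attaching perturbed copies of the $S_\xi$, while perturbing the rest arbitrarily little.

**Step 2: the base.** Put the capped surface in general position, and let $B$ be the complement of the other open caps. Choose a conformal parameter with $D=\{|x|\le1\}$. Let $t$ be the signed distance to a smooth extension of $D$, positive on the side where the $S_\xi$ lie. Along $D$ the metric is $e^{2\omega}|dx|^2+dt^2$.

We regard $B$ as the graph of some $u_0\in C^{1,1}$, with $u_0=0$ on $D$. Then $\mathcal H(u_0)=h-f1_D$, where $f>0$ and $h=0$ near $D$. On $D$ the linearized operator has principal part $\Delta$.

Let $d$ now be a new small parameter, and put $R=d/4$. Let $q_i$ be the points of $d\mathbb Z^2\cap D$, and let $Q_i$ be the square of side $d$ centered at $q_i$. The other sheets of the surface cross $D$ along finitely many $C^1$ arcs. We can therefore choose $p_i\in D$, with $|p_i-q_i|\le R$, at distance at least $cd$ from those sheets. We take $p_i=q_i$ for all but $O(1/d)$ indices.

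Write $r=|x-p_i|$. Let $\chi(r)$ be a cutoff equal to $1$ for $r\le5R/8$ and to $0$ for $r\ge7R/8$. Put $\Theta_i=\Delta(\chi\log(r/R))$ for $r>0$, so that $\int\Theta_i=-2\pi$. Put $a_i^0=f(q_i)d^2/2\pi$. Let $\mathcal K$ be the convex set of families $(E_i,a_i)$, with $E_i$ supported in $R/2\le r\le R$, such that
$$\int E_i=-2\pi a_i^0,\qquad \|E_i-a_i^0\Theta_i\|_{L^3}\le d,\qquad |a_i/a_i^0-1|\le d^{1/2}.$$

For such a family, Lemma 1 gives a solution of $\mathcal H(v)=h+\sum E_i$ with
$$\|v-u_0\|_{C^{1,1/3}}\le Cd^{2/3},\qquad \|v-u_0\|_{C^0}=o(d).\tag{4}$$
To see this, put $f^*=\sum E_i+f1_D$, and apply (1) to the functions $E_i+f(q_i)1_{Q_i}$. The rest of $f^*$ is bounded, and is $O(d)$ outside a strip of width $Cd$ about $\partial D$. Morrey's estimate and the trace inequality handle this part. Thus $f^*$ is $O(d^{2/3})$ in $C^{-1,1/3}$ and $O(d)$ in $W^{-1,3}$.

Moreover $f^*/d\to0$ as a distribution. Indeed, each $E_i$ has first moment $o(d^3)$ about $p_i$, and only $O(1/d)$ points were moved. Also, lattice Riemann sums of smooth functions over a disk have error $O(d^{4/3})$, by the classical Poisson summation estimate. Since $W^{1,3}$ embeds compactly in $C^0$, (4) follows.

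Interior estimates give $\|D^2v\|_{L^3(Q_i)}\le Cd^{2/3}$, and $|D^2v|\le C$ for $r\le R/4$.

**Step 3: the necks.** Fix $i$, and write $p,a$ for $p_i,a_i$. Put
$$t_i=v(p)+a\log(2e^{\omega(p)}R/a),\qquad \ell(x)=t_i+Dv(p)(x-p).$$
Let $\xi$ be the tangent plane to the graph of $\ell$ at $(p,t_i)$. For some fixed $r_0$, the surface $S_\xi$ is locally the minimal graph of a uniformly convex function $\sigma$ on $r\le r_0$.

Take the catenoid of waist radius $a$, centered at $(p,t_i)$ and symmetric about $\xi$, for the constant metric at that point. Outside $r\le Ca$ its ends are graphs $\ell+s_\pm$. Shift the upper end vertically by $\sigma-\ell$, and the lower end by $v-v(p)-Dv(p)(x-p)$. Interpolate between the two shifts on $r\le Ca$. Truncate the lower end at $r=R$. Cut off $s_+$ on $r_0/2\le r\le r_0$, and continue by $S_\xi$.

Call the result $G$. Its lower end is a graph $v+s$. For $r\asymp R$,
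$$s=-a\log(r/R)+O(d^{8/3}|\log d|),$$
with the same bound on scaled derivatives.

We consider graphs over $G$ along a transversal field equal to $\partial_t$ on the two graphical ends. We seek $w$ such that $\mathcal H=E_i$ on the lower end, $\mathcal H=0$ on the rest of $\{r\le r_0\}$, and $\mathcal H$ is unchanged elsewhere.

For $w=0$, comparison with the constant metric bounds the error by $C(a/r+a|\log a|)$. On the lower end there is an additional factor $1+|D^2v|$. So the error is $O(d^{4/3})$ in $L^3$. Extend $r$ by a constant outside $\{r\le r_0\}$, and put
$$\|w\|_*=\|r^{-2}w\|_{L^3}+\|r^{-1}\nabla w\|_{L^3}+\|\nabla^2w\|_{L^3}.$$
Then $|w|+r|\nabla w|\le Cr^{4/3}\|w\|_*$, and the nonlinear terms satisfy uniform quadratic estimates in $L^3$.

The linearized operator has a uniformly bounded right inverse. On the complete catenoid, in cylindrical coordinates, it is a multiple of $\partial_\varsigma^2+\partial_\theta^2+2\operatorname{sech}^2\varsigma$, and our norm allows growth $e^{4|\varsigma|/3}$. The Fourier modes $0,\pm1$ are solved by integrating from the waist. The other modes are coercive, with indicial roots of modulus at least $2$. The resulting bound is independent of $a$, by scaling.

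By perturbation we can then solve on $G\cap\{r\le r_1\}$, for a small fixed $r_1$. Cutting off this solution leaves an error supported in $r\ge r_1/2$. Solve for that error on $S_\xi$, with zero 1-jet at the marked point, using Lemma 1. This second solution is $O(r^2)$. Cutting it off at $r\asymp d$ and transferring it to $G$ leaves an error of relative size $o(1)$, which a Neumann series removes.

Replacing $v$ by its affine part changes the operator by $o(1)$. So the contraction argument can use a right inverse depending only on $(\xi,a)$, and continuously so by a partition of unity. We obtain $w$ with
$$\|w\|_*\le Cd^{4/3}.\tag{5}$$

**Step 4: matching.** Join the neck to the base by $u=v+\chi(s+w)$. The function $T_i=\mathcal H(v)-\mathcal H(u)$ is supported in $5R/8\le r\le7R/8$. By (4) and (5),
$$\|T_i-a_i\Theta_i\|_{L^3}\le Cd^{4/3}|\log d| .$$
Put $\lambda_i=-2\pi a_i^0/\int T_i$. Then $\lambda_ia_i=a_i^0(1+O(d^{2/3}|\log d|))$. Hence $(E_i,a_i)\mapsto(\lambda_iT_i,\lambda_ia_i)$ maps $\mathcal K$ to itself.

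This map is weakly continuous. Indeed, weak convergence of the data gives convergence of $v$ and $w$ in $C^1$, and weakly in $W^{2,3}$ near the necks, by uniqueness in the contraction arguments. The Schauder–Tychonoff theorem gives a fixed point. There $\lambda_i=1$ and $T_i=E_i$, so the joined surface is minimal near $D$.

Remove thin collars of the new boundary curves and restore the other caps. Away from $D$, the support of $H$ is that of the old surface together with those of the $S_\xi$.

**Step 5: the result is layered.** Use the waists $c_i$ as new seams, and list the new sheets last. All pieces are embedded and the old seams keep their property, by (4) and (5). The curve $c_j$ lies within $o(d)$ of $(p_j,0)$, and the other old sheets have moved by $o(d)$. So $c_j$ misses them.

It remains to show that the $i$-th new sheet misses $c_j$ for $j\ne i$. Put $r=|p_i-p_j|\ge d/2$. If $r$ is bounded below, this follows from $(*)$. Otherwise, convexity of $\sigma$ and (5) show that the height of the $i$-th sheet over $c_j$ is at least
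$$t_i+Dv(p_i)(p_j-p_i)+cr^2+cd^2|\log d|-Cd^{4/3}r^{4/3}-Cd^2 .$$
By (4), the height of $c_j$ is at most
$$t_i+Dv(p_i)(p_j-p_i)+Cd^{2/3}r^{4/3}+Cd^2(r+d^{1/2})|\log d|+Cd^2 .$$
Young's inequality gives $Cd^{2/3}r^{4/3}\le cr^2/4+C'd^2$. For small $d$ and $r$, the term $cd^2|\log d|$ therefore makes the first height larger. ∎

**Lemma 5.** *Let $P_1,\dots,P_q\subset U$ be compact connected orientable embedded minimal surfaces with boundary in $O$. The set $(\bigcup P_k)\setminus O$ has a neighborhood $V\subset U$ with the following property.*

*Let $M$ be a compact connected embedded surface with $\emptyset\ne\partial M\subset O$, $M\cap\overline O\subset U$ and $\operatorname{supp}H\subset V$. Then $M$ is approximated outside $U$ by compact embedded minimal surfaces with boundary in $O$.*

*Proof.* The open set $\emptyset'$ contains the interior tangent planes of each $P_k$. We claim that $\emptyset''$ contains every plane $\Pi$ at every point $p\in P_k\setminus O$.

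For $\Pi=T_pP_k$, use $P_k$ itself. Otherwise take a catenoid tangent to $\Pi$ at $p$, with axis normal to $T_pP_k$. Choose a compact piece so large that its two collars are almost parallel to $T_pP_k$, and shrink it towards $p$. Continue the collars as two disjoint $C^1$-small graphs over the rest of $P_k$. This surface is embedded and $\emptyset'$-admissible, which proves the claim.

Let $V$ be the open set of points of $U$ at which all planes belong to $\emptyset''$. Then $M$ is $\emptyset''$-admissible, and it is layered with a single piece. Two applications of Lemma 4 give a layered surface whose boundary and mean curvature lie in $O$. Trim it along a small regular level of a smooth function that is positive exactly on $O$. It is now minimal, with no closed component.

Put this surface in general position and trim it again. By Definition 3, the double points between $M_0$ and $M_1$ avoid every seam. As both pieces are embedded, these points form disjoint embedded circles and proper arcs in $U$. The sheet $M_1$ is two-sided along them, and hence so is $M_0$.

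Apply Lemma 3 to these curves one at a time. Then $M_0\cup M_1$ becomes a single embedded piece, and the later seams keep their property. Induction on the number of pieces finishes the proof. ∎

### 3.3. Enlarging the intrinsic diameter

The next lemma is the key to the theorem. Gaining length $\sqrt\delta$ while advancing a distance $\delta$ is Nadirashvili's principle [N]. Our tangent barriers are reminiscent of the labyrinths of [AGL].

**Lemma 6.** *Let $\Sigma$ be a compact connected embedded minimal surface, $U$ an open neighborhood of $\partial\Sigma$, and $\mu>0$. Then $\Sigma$ is approximated outside $U$ by compact connected embedded minimal surfaces $\widehat\Sigma$ such that:*

*(L1) topologically, $\widehat\Sigma$ is obtained by replacing a collar in $U$ of each boundary curve with a connected orientable surface having two boundary curves;*

*(L2) each curve of $\partial\widehat\Sigma$ can be parametrized within distance $\mu$ of the corresponding curve of $\partial\Sigma$;*

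*(L3) every path in $\widehat\Sigma$ from outside $U$ to $\partial\widehat\Sigma$ has length greater than $1$.*

*Proof.* We treat all boundary curves simultaneously and describe the construction near one of them.

**Step 1: the scroll.** Let $\alpha:\mathbb R\to\mathbb R^2$ be the unit speed curve with $\alpha(0)=0$, $\alpha'(0)=(1,0)$ and curvature
$$\kappa(\sigma)=\frac1{1+e^{20-2\sigma}}+\frac1{1+e^{20+2\sigma}} .$$
It is symmetric about the second axis, and $\kappa$ increases strictly for $\sigma>0$. By the Tait–Kneser theorem, $\alpha([\sigma,\infty))$ is embedded and lies in the osculating disk at $\sigma$, for every $\sigma\ge0$.

We have $\int_0^{10}\kappa\le1$ and $\kappa(10)>1/2$. So the first coordinate of $\alpha$ increases to more than $5$ on $[0,10]$, and stays above $1$ afterwards. Thus $\alpha$ is injective, lies in the disk of radius $15$, and approaches the second axis only at $\sigma=0$.

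Choose an analytic curve $\Gamma\subset\operatorname{int}\Sigma$, parallel and very close to the boundary curve. Let $e_1$ be the normal of $\Sigma$ along $\Gamma$, and $e_2$ the conormal pointing away from that boundary curve. For small $\varepsilon$, the tube $T$ of radius $20\varepsilon$ about $\Gamma$ lies in $U$ and contains the surface
$$\Lambda(\sigma,s)=\Gamma(s)+\varepsilon\alpha_1(\sigma)e_1(s)+\varepsilon\alpha_2(\sigma)e_2(s).$$
This surface meets $\Sigma$ only along $\Gamma$, and transversally. Its mean curvature $\kappa/\varepsilon+O(1)$ is bounded below by a positive constant. Fix such an $\varepsilon$, small also compared with $\mu$.

Use coordinates $(\sigma,s,\rho)$ on the immersed normal neighborhood of $\Lambda$, where the signed distance $\rho$ increases towards the convex side. These coordinates are analytic, uniformly in $\sigma\in\mathbb R$.

Björling's formula gives a minimal annulus tangent to the level $\rho=\rho_0$ along the circle $\sigma=\sigma_0$. Its width and its $C^3$ bounds are uniform in $\sigma_0$ and in small $\rho_0$. Along that circle, the Laplacian of $\rho$ on the annulus equals the mean curvature of the level. Hence, on a uniform width of the annulus,
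$$\rho-\rho_0\asymp(\sigma-\sigma_0)^2,\qquad |\nabla\rho|\le C|\sigma-\sigma_0| .\tag{6}$$

We shall take $J=\lceil C_1\delta^{-1/2}\rceil$ steps of height $\delta$, where $C_1$ depends only on the constants in (6). Each step widens the range of $\sigma$ by at most $C\sqrt\delta$. So everything happens in a region
$$\mathcal C=\{|\sigma|<\sigma^*,\ |\rho|<(J+5)\delta\},$$
with $\sigma^*$ independent of $\delta$. Since $J\delta\to0$, this region is embedded in $T$ for small $\delta$. Fix such a $\delta$. From now on, conditions on $\rho$ describe subsets of $\mathcal C$.

**Step 2: growing along the scroll.** Let $\Sigma_1$ be $\Sigma$ trimmed at $\rho=3\delta$. Its *main body* is the part outside $\{\rho>0\}$. We construct compact embedded minimal surfaces $\Sigma_j$ with
$$\partial\Sigma_j\subset\{\rho>(j+1)\delta\},\qquad \Sigma_j\cap\{\rho\ge0\}\subset\{|\sigma|<Cj\sqrt\delta\}.$$

Given $\Sigma_j$, take finitely many of the annuli (6), with $\rho_0=(j+\frac1{10})\delta$, and cut them at $\rho=(j+3)\delta$. Call them $P_k$. Space them so closely that their lower envelope stays below $(j+\frac14)\delta$ for $|\sigma|\le Cj\sqrt\delta$.

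By (6), a path in $\bigcup P_k$ that crosses the shell
$$W_j=\{(j+\tfrac13)\delta\le\rho\le(j+\tfrac23)\delta\}$$
has length at least $2c\sqrt\delta$. By the Arzelà–Ascoli theorem, the bound $c\sqrt\delta$ holds in some thin neighborhood $U_j\subset\{\rho>j\delta\}$ of $\bigcup P_k$. Let $V$ be given by Lemma 5 for $U_j$ and $O=\{\rho>(j+2)\delta\}$.

Smooth the lower envelope to an annular graph $A\subset V$, transversal to $\Sigma_j$, with $\partial A\subset O$. Cut $\Sigma_j$ along $A$ and keep the component containing the main body. Its boundary consists of disjoint circles in $A$. At least one is essential, because their sum is homologous mod $2$ to the core of $T$.

Close the inessential circles by nested disks just above $A$. Continue the essential ones by disjoint annuli, parallel to $A$ and above these disks, out to one end of $A$. After smoothing the corners we have a surface to which Lemma 5 applies. Let $\Sigma_{j+1}$ be the result. If the approximation is close enough, then $\Sigma_{j+1}\cap W_i\subset U_i$ for all $i\le j$.

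Finally, cut $\Sigma_{J+1}$ along a transversal level annulus $\Lambda'$ between the heights $(J+1)\delta$ and $(J+2)\delta$. Let $\Sigma'$ be the component containing the main body. A path in $\Sigma'$ from outside the tubes to $\partial\Sigma'$ crosses all the shells. Its length is at least $Jc\sqrt\delta$, which exceeds $2$ if $C_1>2/c$.

**Step 3: orientability.** The surface $\Sigma'\cap T$ is connected and meets $\partial T$ in one longitude. Let $Y$ be the union of $\Lambda'$ and the part of the strip $\{\Gamma(s)-te_2(s):t>0\}$ between $\Lambda'$ and $\partial T$. This set misses the interior of $\Sigma'$ and retracts onto a second, parallel longitude.

Consequently $\Sigma'\cap T$, a chain in $Y$ and an annulus in $\partial T$ together form a mod $2$ cycle in $\mathbb R^3$. Every transversal loop meets this cycle an even number of times. Hence $\Sigma'\cap T$ is two-sided, and so orientable.

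**Step 4: a single boundary curve.** Divide $T$ into cells by flat normal disks, transversal to $\Sigma'$ and $\partial\Sigma'$. Choose the cells of diameter less than $\mu/2$, but much longer than $\varepsilon$.

Every component of $\Sigma'$ in a cell contains part of $\partial\Sigma'$. For the component that meets $\partial T$, follow its intersection arc in an end disk. Any other component that missed $\partial\Sigma'$ would have its boundary in the two end disks, and in both by the convex hull property. Take a point of it halfway between the disks as origin, with the $x_3$-axis parallel to the line joining their centers. The subharmonic function $x_1^2+x_2^2-x_3^2$ would vanish there and be negative on the boundary, which is impossible.

Each disk meets $\Sigma'$ in circles and arcs, and exactly one arc reaches $\partial T$. Close every other arc by a nearby parallel arc in the disk. Along the latter attach a thin ribbon transversal to the disk. The closed curves so formed are two-sided in the surface, so orientability is preserved.

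The boundary now crosses each disk exactly once. In each cell it consists of one arc and some circles. The surface does not separate the cell, because each of its components has a free edge there. We can therefore join the circles to the arc by further ribbons in the cell, respecting the orientation.

The resulting boundary is one curve that runs once through each cell in turn. Lemma 2 makes a thinner version of this surface minimal. This gives (L1) and (L2). A path to the new boundary must first reach the perturbed $\partial\Sigma'$, so (L3) holds as well. ∎

## 4. The main theorem

The theorem in the introduction follows from the next one.

**Theorem 1.** *Let $\Sigma\subset\mathbb R^3$ be a compact connected embedded minimal surface. Let $\mathcal R$ be an open connected surface whose ends all have infinite genus. Assume that $\mathcal R$ contains a copy of $\Sigma$, and that each component of $\mathcal R\setminus\Sigma$ has noncompact closure and a single boundary curve.*

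*Then, for any $\mu>0$, there is a complete embedded minimal surface $M\subset\mathbb R^3$ such that:*

*(i) $M$ is homeomorphic to $\mathcal R$.*

*(ii) $\mathcal L(M)$ is disjoint from $M$ and has Hausdorff dimension one. Distinct ends have disjoint limit sets.*

*(iii) Outside the $\mu$-neighborhood of $\partial\Sigma$, $M$ coincides with an arbitrarily small smooth perturbation of $\Sigma$.*

*(iv) $\delta^H(\overline M,\Sigma)<\mu$ and $\delta^H(\mathcal L(M),\partial\Sigma)<\mu$.*

*(v) The limit set of each isolated end is a Jordan curve. If a curve of $\partial\Sigma$ cuts off exactly one end, that Jordan curve can be parametrized within distance $\mu$ of it.*

The proof applies Lemma 6 recursively in nested tubes, and uses Lemma 2 to insert the topology of $\mathcal R$. Completeness comes from (L3), the topological type from (L1), and the Jordan curves from (L2).

### 4.1. Proof of Theorem 1

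Exhaust $\mathcal R$ by compact connected subsurfaces $\Sigma=\mathcal R_0\subset\mathcal R_1\subset\cdots$, such that each component of $\mathcal R\setminus\mathcal R_j$ has noncompact closure and one boundary curve. Then $\mathcal R_{j+1}$ is obtained from $\mathcal R_j$ by taking, at each boundary curve, the boundary connected sum with a compact connected surface with boundary.

We construct compact connected embedded minimal surfaces $\Sigma_j$, starting with $\Sigma_0=\Sigma$. Their boundary curves correspond to those of $\mathcal R_j$. We also construct unions $T_j$ of disjoint closed tubes about these curves, and numbers $\mu_j>0$.

Given $\Sigma_j$, choose $\mu_j<2^{-j-4}\mu$. Choose $T_j$ of radius less than $\mu_j$, and so thin that the following hold:

(A$_j$) $\Sigma_j\cap T_j$ is a collar of $\partial\Sigma_j$, transversal to $\partial T_j$.

(B$_j$) For $j\ge1$, $T_j\subset\operatorname{int}T_{j-1}$, and every path in $\Sigma_j$ from $\partial T_{j-1}$ to $T_j$ has length greater than $1/2$.

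(C$_j$) For $j\ge1$, $T_j$ is covered by balls whose radii satisfy $\sum r^{1+1/j}<1/j$.

Apply Lemma 6 to $\Sigma_j$, $\operatorname{int}T_j$ and $\mu_j$. Near one point of each new boundary curve, attach an embedded copy of the required compact surface, of diameter less than $\mu_j$ and inside $T_j$. This is possible because every compact connected surface with nonempty boundary embeds in $\mathbb R^3$.

Apply Lemma 2 to the union of the minimal part and spines of these copies. Let $\Sigma_{j+1}$ be a thin minimal neighborhood of that union. By (L3), condition (B$_{j+1}$) can be met. By (L2), each curve of $\partial\Sigma_j$ has a successor in $\partial\Sigma_{j+1}$ parametrized within $3\mu_j$ of it.

Outside a compact subset of $\operatorname{int}T_j$ we have $\Sigma_{j+1}=\Phi_j(\Sigma_j)$. Take the $\Phi_j$ so close to the identity that their infinite compositions converge smoothly to diffeomorphisms. We also require that they preserve the transversality and the length bounds already obtained.

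Then $\Sigma_j$ converges smoothly, with multiplicity one, to a connected minimal surface $M$ properly embedded in $\mathbb R^3\setminus\bigcap T_j$. The compact surfaces $M\setminus\operatorname{int}T_j$ exhaust $M$. We check the conclusions.

- A divergent path runs from $\partial T_{j-1}$ to $T_j$ for all large $j$. By (B$_j$) it has infinite length, so $M$ is complete.

- By (L1), $M$ is obtained from $\mathcal R$ by adding a locally finite family of orientable handles. This preserves the space of ends, the set of nonorientable ends and the orientability class, including its parity. All ends of both surfaces have infinite genus. These invariants determine the surface, by the Kerékjártó–Richards theorem [R]. This proves (i).

- The ends of $M$ correspond to the nested sequences of components of the $T_j$. The limit set of an end is the intersection of its tubes. Hence $\mathcal L(M)=\bigcap T_j$, and distinct ends have disjoint limit sets. By (C$_j$), the dimension of $\mathcal L(M)$ is at most one.

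- The successors of any boundary curve converge uniformly to a curve in $\mathcal L(M)$. For $j\ge1$, let $d_j$ be the least distance between two points of a curve of $\partial\Sigma_j$ whose parameters are at least $1/j$ apart. We choose the $\mu_l$ so that $3\sum_{l\ge j}\mu_l<d_j/3$ for every such $j$. Then all these limit curves are injective. This completes (ii).

- An isolated end is eventually cut off by a single curve and its successors. This gives (v). Statements (iii) and (iv) follow from the choice of the $\mu_j$ and the $\Phi_j$. ∎

### 4.2. Some consequences of Theorem 1

**Corollary 1.** *Every open connected surface whose ends all have infinite genus admits a complete minimal embedding that is proper in some bounded domain of $\mathbb R^3$. For surfaces with countably many ends, the embedded Calabi–Yau conjecture holds in both directions.*

*Proof.* Apply Theorem 1 to a flat disk. The surface $M$ is proper in the complement of $\mathcal L(M)$ in a large ball. This open set is connected, because $\mathcal L(M)$ has dimension one.

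Conversely, suppose that a complete embedded minimal surface has countably many ends, one of them of finite genus. That end has a noncompact representative with compact boundary and finite genus. By [CM, MR, MPR] this representative is proper in $\mathbb R^3$, and hence unbounded. ∎

**Corollary 2.** *Every compact connected embedded minimal surface in $\mathbb R^3$ is a Hausdorff limit of closures of complete embedded minimal surfaces. These can always be chosen nonorientable.*

*Proof.* Form $\mathcal R$ by attaching a nonorientable end to each boundary curve, and use (iv). ∎

### 4.3. The case of one end

**Corollary 3.** *For every Jordan curve $\Gamma\subset\mathbb R^3$ and every $\mu>0$ there is a Jordan curve of Hausdorff dimension one, uniformly within $\mu$ of $\Gamma$, that bounds a complete embedded orientable minimal surface with one end.*

*Proof.* Approximate $\Gamma$ by a smooth Jordan curve. By Hardt and Simon [HS], the latter bounds a compact orientable embedded minimal surface, smooth up to the boundary. This surface is connected, since it has no closed component. Form $\mathcal R$ by attaching one orientable end of infinite genus, and apply (ii) and (v). ∎

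Corollaries 1 and 3 prove the theorem stated in the introduction.
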